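# Uniqueness of extremals for the fractional Sobolev inequality when 1 < p < 2

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $0<s<1$, $1<p<2$ and $sp<N$. We prove that the extremals of the Sobolev inequality for the Gagliardo seminorm $[\,\cdot\,]_{s,p}$ on $\mathbb R^N$ are unique up to translations, dilations and constant multiples. More generally, the positive radially decreasing solution of the critical fractional $p$-Laplace equation is unique up to dilation, and it is radially nondegenerate. The proof combines a quantitative form of the Brezis–Oswald comparison argument of Iannizzotto and Livrea with an oscillation theorem for nonlocal operators that needs no extension problem.

## 1. Introduction

Let $N\ge1$, $0<s<1$ and $1<p<N/s$. Put
$$q=\frac{Np}{N-sp},\qquad \gamma=\frac{N-sp}{p-1},\qquad j(t)=|t|^{p-2}t .$$
The fractional Sobolev inequality is
$$S\|u\|_q^p\le [u]_{s,p}^p:=\iint\frac{|u(x)-u(y)|^p}{|x-y|^{N+sp}}\,dx\,dy \tag{1.1}$$
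on $D^{s,p}=\{u\in L^q(\mathbb R^N):[u]_{s,p}<\infty\}$, with $S$ the best constant. Define the fractional $p$-Laplacian $\mathcal A$ by
$$\langle \mathcal Au,\zeta\rangle=\frac12\iint\frac{j(u(x)-u(y))(\zeta(x)-\zeta(y))}{|x-y|^{N+sp}}\,dx\,dy .$$
Suitably normalized positive extremals of (1.1) are weak solutions of
$$\mathcal Au=u^{q-1},\qquad u\in D^{s,p}. \tag{1.2}$$
A *bubble* is a bounded, positive, radially nonincreasing solution of (1.2). If $u$ is a bubble, so is $u_\lambda(x)=\lambda^{N/q}u(\lambda x)$.

### Previous results

The extremals were classified by Aubin and Talenti [1, 14] in the local case $s=1$, by Lieb [12] for $p=2$, and by Frank and Seiringer [9] for $p=1$. For $p=2$, Chen, Li and Ou [5] classified the positive solutions of (1.2). For other $p$ there is no ODE reduction, Kelvin transform or integral representation. The best results known to us are the following, and we use both.

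**(A)** (Brasco–Mosconi–Squassina [3, Theorem 1.1, Remark 1.2, Proposition 3.1].) Extremals exist. Each is a bubble after a translation and multiplication by a constant. For every bubble $u$, the limit of $|x|^\gamma u(x)$ at infinity exists in $(0,\infty)$.

**(B)** (Xu–Yang [15].) If $N\ge2$ and $1<p\le2$, every nontrivial nonnegative continuous solution of (1.2) is a translate of a bubble.

Neither result compares two bubbles. The authors of [3] remark that classification seems very hard even for radial functions. They conjecture that the extremals form a single orbit of the symmetry group, with profile $(1+|x|^{p/(p-1)})^{(sp-N)/p}$. To our knowledge, uniqueness has not been established for any $p\in(1,\infty)\setminus\{2\}$.

### New results

**Theorem 1.** *Let $N\ge1$, $0<s<1$, $1<p<2$ and $sp<N$. If $u,v$ are bubbles, then $u=v_\lambda$ for some $\lambda>0$. Consequently, for a fixed bubble $u$:*

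1. *the extremals of (1.1) are exactly the functions $c\,u_\lambda(\cdot-x_0)$ with $c\ne0$, $\lambda>0$, $x_0\in\mathbb R^N$;*
2. *if $N\ge2$, the nontrivial nonnegative continuous solutions of (1.2) are exactly the functions $u_\lambda(\cdot-x_0)$.*

**Theorem 2.** *Under the same assumptions, let $u$ be a bubble. Consider the second variation*
$$\frac{p-1}2\iint\frac{|u(x)-u(y)|^{p-2}(\psi(x)-\psi(y))^2}{|x-y|^{N+sp}}\,dx\,dy-(q-1)\int u^{q-2}\psi^2\,dx$$
*on the radial functions $\psi$ for which the double integral and $\int|x|^{-sp}u^{p-2}\psi^2$ are finite. It has Morse index one, and its kernel is spanned by $\frac Nq u+x\cdot\nabla u$.*

This settles the uniqueness part of the conjecture for all $1<p<2$. We make no claim about the explicit formula. The case $p>2$ remains open, since the kernel inequalities in Lemma 5 use $p<2$.

### Method

Iannizzotto and Livrea [10] prove a comparison principle of Brezis–Oswald type [4] by testing with $(z^p-w^p)^+/z^{p-1}$ and $(z^p-w^p)^+/w^{p-1}$. They use only the sign of the interaction between $\{z>w\}$ and its complement. We keep this term and compare a bubble with its own dilates. This bounds $|u'|$ from above and below (Section 2).

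These bounds give a workable spectral theory for the singular linear equation satisfied by $u-v$ (Section 3). We show that its second eigenfunctions change sign at most twice (Section 4) and have nonzero weighted integral (Section 5). Varying the relative scale of $u$ and $v$ then gives uniqueness (Section 6).

The use of oscillation bounds in nonlocal uniqueness problems is due to Frank, Lenzmann and Silvestre [7, 8], who rely on an extension problem. Following the difference of two solutions through all relative scales as a second eigenfunction is the strategy of Lu [13] for Hardy–Littlewood–Sobolev extremals. That work treats Riesz potentials of order at least two, whose radial kernels are totally positive of order two. Neither tool is available here. We use instead inequalities for "circular" $2\times2$ minors, of the kind found in planar electrical networks [6].

### Notation

From now on $1<p<2$, and all functions are radial. Write $dm=|\mathbb S^{N-1}|r^{N-1}dr$, and $\delta f=f(r)-f(\rho)$ for $r<\rho$. Let $k(r,\rho)=k(\rho,r)$ be the mean of $|x-y|^{-N-sp}$ over $|x|=r$, $|y|=\rho$. Then
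$$\langle\mathcal Au,\zeta\rangle=\iint_{r<\rho}k\,j(\delta u)\,\delta\zeta\,dm\,dm .$$
Expanding the spherical mean in iterated Laplacians gives the classical formula
$$k(r,\rho)=\rho^{-N-sp}F(r^2/\rho^2)\quad(r<\rho),\qquad F={}_2F_1\big(\tfrac{N+sp}2,\tfrac{2+sp}2;\tfrac N2;\cdot\big). \tag{1.3}$$
Here $F(0)=1$ and all Taylor coefficients of $F$ are positive. Hence $t\mapsto\log F(e^t)$ has positive first and second derivatives, and
$$\partial_r\log k>0,\qquad\partial_\rho\log k<0,\qquad\partial_r\partial_\rho\log k<0\qquad(0<r<\rho). \tag{1.4}$$
The kernel $k$ is homogeneous of degree $-N-sp$, and $k\asymp|r-\rho|^{-1-sp}$ on compact subsets of $(0,\infty)^2$. By (A), every bubble satisfies $u\asymp(1+r)^{-\gamma}$. Since $\gamma(q-p)=sp+\frac{sp}{p-1}$ and $\gamma(q-1)>N$, we have
$$r^{sp}u^{q-p}\le C\min(r,1/r)^{sp},\qquad \int u^{q-1}dm<\infty. \tag{1.5}$$

## 2. Comparison with remainder

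**Lemma 3.** *Let $z,w\in D^{s,p}$ be comparable to $(1+r)^{-\gamma}$. Suppose that $\Omega=\{z>w\}$ is bounded and has positive measure. Let $f,g$ be bounded, and suppose that $\mathcal Az\le f$ and $\mathcal Aw\ge g$ when tested against bounded nonnegative functions in $D^{s,p}$ vanishing off $\Omega$. Then, for all $r$ in a subset of $\Omega$ of positive measure,*
$$\int_{\Omega^c}k(r,\rho)\Big[j\Big(1-\frac{z(\rho)}{z(r)}\Big)-j\Big(1-\frac{w(\rho)}{w(r)}\Big)\Big]dm(\rho)\le\frac{f(r)}{z(r)^{p-1}}-\frac{g(r)}{w(r)^{p-1}}. \tag{2.1}$$
*The integrand is nonnegative.*

*Proof.* Following [10], put $\varphi=(z^p-w^p)^+$. The functions $\varphi/z^{p-1}$ and $\varphi/w^{p-1}$ are one-homogeneous Lipschitz functions of $(z,w)$ on a cone $\{z/C\le w\le Cz\}$. They are therefore admissible, and
$$\langle\mathcal Az,\varphi z^{1-p}\rangle-\langle\mathcal Aw,\varphi w^{1-p}\rangle\le\int_\Omega\varphi\,(fz^{1-p}-gw^{1-p})\,dm .$$
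A pair of points in $\Omega$ contributes to the left side $k$ times
$$\big[|\delta w|^p-j(\delta z)\,\delta(w^pz^{1-p})\big]+\big[|\delta z|^p-j(\delta w)\,\delta(z^pw^{1-p})\big].$$
This is nonnegative by the discrete Picone inequality [2]:
$$j(a-b)(c^pa^{1-p}-d^pb^{1-p})\le|c-d|^p\qquad(a,b,c,d>0).$$
The pairs with exactly one point in $\Omega$ contribute the integral of $\varphi(r)$ times the left side of (2.1). For these pairs $z(\rho)/z(r)\le w(\rho)/w(r)$, which gives the sign of the integrand. The remaining pairs contribute zero. Since $\varphi>0$ on $\Omega$, the lemma follows. ∎

**Proposition 4.** *A bubble $u$ is locally Lipschitz on $(0,\infty)$ and satisfies $r|u'|\le Cu$. On each compact subset of $(0,\infty)$ we have $-u'\ge c>0$ a.e.*

*Proof.* For $0<h\le1$ put $u^h(r)=u(e^{-h}r)$. Then $u^h\ge u$ and $\mathcal Au^h=e^{-sph}(u^h)^{q-1}$.

**Upper bound.** Let $\xi=u^h/u\in[1,C]$, $M=\operatorname{ess\,sup}\xi$ and $t=(1+M)/2$. It suffices to prove $M-1\le Ch$. This is clear if $t\le e^{\gamma h}$. Otherwise $\Omega=\{\xi>t\}$ has positive measure, and it is bounded because $\xi\to e^{\gamma h}$ at infinity.

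Apply Lemma 3 with $z=u^h$ and $w=tu$. By (1.5), the right side of (2.1) is at most
$$z^{q-p}-u^{q-p}\le Cr^{-sp}(M-1).$$
For $\rho\in(r,2r)\setminus\Omega$, both arguments of $j$ lie in $[0,1]$, where $j'\ge p-1$. They differ by
$$\frac{u(\rho)}{u(r)}\,\frac{\xi(r)-\xi(\rho)}{\xi(r)}\ge c\,(t-\xi(\rho)).$$
On $\Omega$ we have $t-\xi<0$. Scaling $\rho=r\tau$ therefore gives, for $0<\varepsilon<1$,
$$\int_{1+\varepsilon}^2k(1,\tau)\,(t-\xi(r\tau))\,dm(\tau)\le C(M-1).$$
Since $u$ is monotone,
$$\int_1^2(\xi(r\tau)-1)\,d\tau\le C\int_r^{2r}\log\xi\,\frac{d\rho}\rho\le Ch\log\frac{u(r/e)}{u(2r)}\le Ch .$$
Hence
$$\frac{M-1}2\int_{1+\varepsilon}^2k(1,\tau)\,dm(\tau)\le C(M-1)+C_\varepsilon h .$$
The integral tends to infinity as $\varepsilon\to0$. Fixing $\varepsilon$ small gives $M-1\le Ch$.

**Lower bound.** First, $u(r)<u(0):=u(0+)$ for $r>0$. Indeed, if $u$ were constant on $(0,r_1)$, the equation there would read
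$$\int_{r_1}^\infty k(r,\rho)\,j(u(0)-u(\rho))\,dm(\rho)=u(0)^{q-1},$$
and the left side is strictly increasing in $r$.

It thus suffices to show that for each $0\le\beta\in C_c^\infty((0,u(0)))$ there is $\varepsilon>0$ with
$$u^h\ge u+\varepsilon h\,\beta(u)\qquad(0<h<\varepsilon).$$
Suppose not. Then there are $h_n\to0$ and $0<\tau_n=o(h_n)$ such that, with $z_n=u+\tau_n\beta(u)$ and $w_n=u^{h_n}$, the open sets $\Omega_n=\{z_n>w_n\}$ are nonempty. They lie in a fixed compact subset of $(0,\infty)$.

Put $b_n=(1+\tau_n\beta'(u))^{p-1}$. Taylor's formula at each of the two points gives, for $\zeta\ge0$,
$$j(\delta z_n)\,\delta\zeta\le j(\delta u)\,\delta(b_n\zeta)+C\tau_n|\delta u|^p\,(\zeta(r)+\zeta(\rho)).$$
By the upper bound, $\int k|u(r)-u(\rho)|^p\,dm(\rho)$ is locally bounded in $r>0$. So $\mathcal Az_n\le u^{q-1}+C\tau_n$ on $\Omega_n$.

Lemma 3 provides points $r_n\in\Omega_n$ satisfying (2.1), and we may assume $r_n\to r_0>0$. At $r_n$ we have $u\le w_n<z_n\le u+C\tau_n$. So the right side of (2.1) equals $sp\,h_nu(r_0)^{q-p}+o(h_n)$.

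Set $J(\rho)=j(u(r_0)-u(\rho))$, a nondecreasing, locally absolutely continuous function. If $\rho\ne r_0$ and $u'(\rho)<0$, then $w_n(\rho)-z_n(\rho)=h_n\rho|u'(\rho)|+o(h_n)$. Thus $\rho\notin\Omega_n$ for large $n$, and the bracket in (2.1), divided by $h_n$, tends to $u(r_0)^{1-p}\rho J'(\rho)$. Fatou's lemma yields
$$\int\rho\,k(r_0,\rho)J'(\rho)\,dm(\rho)\le sp\,u(r_0)^{q-1}. \tag{2.2}$$
In view of the singularity of $k$, this implies
$$|J(\rho)|\le C|\rho-r_0|^{1+sp}. \tag{2.3}$$

The function $\rho^Nk(r_0,\rho)$ increases from $0$ on $(0,r_0)$ and decreases to $0$ on $(r_0,\infty)$. Tonelli's theorem therefore justifies integrating by parts in (2.2). By Euler's identity for $k$, the left side of (2.2) equals $\int(sp\,k+r_0\partial_rk)J\,dm$. By (1.4), $J\,\partial_rk\ge0$, with strict inequality for large $\rho$. Hence
$$\int k(r_0,\rho)J(\rho)\,dm(\rho)<u(r_0)^{q-1}. \tag{2.4}$$

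We show that (2.3) forces equality in (2.4). Test (1.2) with a Lipschitz function $\eta\ge0$ supported in $|r-r_0|\le\ell$, with $\int\eta\,dm=1$ and $|\eta'|\le C\ell^{-2}$. Let $I=(r_0-2\ell,r_0+2\ell)$. By monotonicity and Jensen's inequality,
$$\int_{I\cap(I-t)}(u(r)-u(r+t))^{p-1}dr\le C\ell^{2-p}(t\operatorname{osc}_Iu)^{p-1}.$$
Multiplying by $C\ell^{-2}t^{-sp}$ and integrating over $0<t<4\ell$, we see that the pairs in $I\times I$ contribute at most $C\ell^{-sp}(\operatorname{osc}_Iu)^{p-1}$. This is $O(\ell)$ by (2.3). The other pairs contribute
$$\int\eta(r)\int_{I^c}k(r,\rho)\,j(u(r)-u(\rho))\,dm(\rho)\,dm(r).$$
Here $|j(u(r)-u(\rho))|\le|J(r)|+|J(\rho)|$, so by (2.3) the inner integrand is bounded by $C(1+\rho)^{-N-sp}$. Letting $\ell\to0$ gives equality in (2.4), a contradiction. ∎

## 3. The linear equation for a difference

Let $u$ be a bubble, and let $v$ be a bubble or zero. Put $\mathbf u=(u,v)$ and
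$$\Phi(A,B)=\frac{A^{p-1}-B^{p-1}}{A-B}=(p-1)\int_0^1(tA+(1-t)B)^{p-2}dt .$$
This function decreases in each variable, and
$$(p-1)\max(A,B)^{p-2}\le\Phi(A,B)\le\max(A,B)^{p-2}.$$
Define a symmetric kernel and three weights by
$$K(r,\rho)=k(r,\rho)\,\Phi(\delta\mathbf u)\quad(r<\rho),\qquad\omega=\Phi(\mathbf u),\qquad W=\frac{u^{q-1}-v^{q-1}}{u-v},\qquad V=\frac W\omega .$$
Quotients are extended by continuity where $u=v$. The weight $\omega$ is increasing. With $\kappa=\frac{q-1}{p-1}>1$,
$$V=\kappa\int_0^1\big(tu^{p-1}+(1-t)v^{p-1}\big)^{\kappa-1}dt .$$
This is a two-function version of the Brezis–Oswald quotient $u^{q-1}/u^{p-1}$. It is strictly decreasing, and
$$\theta:=r^{sp}V\le\kappa\, r^{sp}(u^{q-p}+v^{q-p})\le C\min(r,1/r)^{sp}. \tag{3.1}$$

**Lemma 5.** *For $0<a<b<c<d$,*
$$K(a,c)K(b,d)<\min\{K(a,b)K(c,d),\ K(a,d)K(b,c)\}, \tag{3.2}$$
$$K(a,c)\,\omega(b)<\min\{K(a,b)\,\omega(c),\ \omega(a)K(b,c)\}. \tag{3.3}$$
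*If $g$ is smooth, symmetric and compactly supported in $(0,\infty)^2$ off the diagonal, then (3.2) also holds for $K(1+\varepsilon g)$ when $\varepsilon$ is small.*

*Proof.* All second partial derivatives of $\log\Phi$ are nonnegative. For the pure ones, note that $\Phi$ is an integral of log-convex functions. For the mixed one, with $\alpha=p-1\in(0,1)$,
$$\partial_A\partial_B\log\Phi=\frac{\alpha^2(AB)^{\alpha-1}}{(A^\alpha-B^\alpha)^2}-\frac1{(A-B)^2}.$$
Writing $A/B=e^{2x}$, its nonnegativity is the inequality $|\sinh\alpha x|\le\alpha|\sinh x|$. Consequently
$$\Phi(X+Y)\Phi(X+Z)\le\Phi(X)\Phi(X+Y+Z)$$
for $X=\mathbf u(b)-\mathbf u(c)$, $Y=\mathbf u(a)-\mathbf u(b)$ and $Z=\mathbf u(c)-\mathbf u(d)$. Monotonicity also gives $\Phi(X+Y)\Phi(X+Z)\le\Phi(Y)\Phi(Z)$. So $\Phi(\delta\mathbf u)$ satisfies the non-strict form of (3.2), even for $d=\infty$.

By (1.4), $k$ satisfies (3.2) strictly, and $k(a,c)<\min\{k(a,b),k(b,c)\}$. Multiplying these inequalities proves (3.2) and (3.3). Finally, $k(1+\varepsilon g)$ still satisfies (1.4) for small $\varepsilon$. ∎

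Set $d\nu=r^{-sp}\omega\,dm$, so that $W\,dm=\theta\,d\nu$. Define
$$\mathcal E(\psi,\zeta)=\iint_{r<\rho}K\,\delta\psi\,\delta\zeta\,dm\,dm,\qquad(\psi,\zeta)=\int\psi\zeta\,W\,dm,$$
$$H=\{\psi\in L^2(\nu):\mathcal E(\psi):=\mathcal E(\psi,\psi)<\infty\}.$$
Let $\mathcal D$ be the space of continuous piecewise linear functions on $[0,\infty)$, with finitely many pieces, that are constant near $0$ and vanish near $\infty$.

**Lemma 6.**

1. *We have $\mathcal E(\psi)\ge c_0\int\psi^2d\nu$ on $H$, where $c_0>0$ depends only on $N,s,p$. In particular $(H,\mathcal E)$ is a Hilbert space.*
2. *The space $\mathcal D$ is dense in $H$, and $\eta\psi\in H$ for $\eta\in\mathcal D$, $\psi\in H$.*
3. *The embedding $H\subset L^2(W\,dm)$ is compact.*
4. *The function $\phi=u-v$ lies in $H$, and $\mathcal E(\phi,\zeta)=(\phi,\zeta)$ for all $\zeta\in H$.*

*Proof.* (1) For $r<\rho$ we have $K\ge\rho^{-N-sp}\omega(r)$. Hence
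$$\mathcal E(\psi)\ge|\mathbb S^{N-1}|\int_1^\infty t^{-1-sp}\,\|\psi-\psi(t\,\cdot)\|^2_{L^2(\nu)}\,dt .$$
Since $\omega$ increases, $\|\psi(t\,\cdot)\|_{L^2(\nu)}\le t^{-(N-sp)/2}\|\psi\|_{L^2(\nu)}$. The triangle inequality gives the bound, and Fatou's lemma gives completeness.

(2) By Proposition 4, on compact subsets of $(0,\infty)^2$,
$$K\asymp|r-\rho|^{-1-2\sigma},\qquad\sigma=\tfrac12(2-p+sp)\in(0,1). \tag{3.4}$$
Let $\eta\in\mathcal D$ be constant on $[0,a]$ and zero on $[b,\infty)$. A pair $r<\rho$ with $\delta\eta\ne0$ either lies in $[a/2,2b]^2$, or satisfies $r<b$, $\rho>a$ and $K\le C\rho^{-N-sp}$. Thus
$$\int K(r,\rho)(\eta(r)-\eta(\rho))^2dm(\rho)\le C(1+r)^{-N-sp}\le Cr^{-sp}\omega(r).$$
This shows that $\eta\in H$ and $\eta H\subset H$. We now approximate $\psi\in H$ in three steps.

*Cutting off at infinity.* Let $\eta=\min\{1,(u/\varepsilon-1)^+\}$. Then $|\delta\eta|\le C\,\delta u/u(r)$ uniformly in $\varepsilon$. Proposition 4 gives $\delta u\le Cu(r)\log(\rho/r)$. Since $v\le Cu$,
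$$\int_r^\infty K\,\frac{(\delta u)^2}{u(r)^2}\,dm(\rho)\le u(r)^{-2}\int_r^\infty k\,(\delta u)^p\,dm(\rho)\le Cr^{-sp}u(r)^{p-2}\le Cr^{-sp}\omega(r).$$
Now $\delta((1-\eta)\psi)=(1-\eta(\rho))\delta\psi-\psi(r)\delta\eta$. By dominated convergence, $\eta\psi\to\psi$ in $H$ as $\varepsilon\to0$.

*Flattening at zero.* Let $\psi^a(r)=\psi(\max(r,a))$ and $e(r)=\int_r^\infty K(\delta\psi)^2dm(\rho)$, so that $e\in L^1(m)$. Since $K(r,\rho)\le K(a,\rho)$ for $r<a<\rho$,
$$\mathcal E(\psi-\psi^a)\le2\int_0^ae\,dm+2\,m((0,a))\,e(a).$$
The right side tends to zero along a suitable sequence $a\to0$.

*Smoothing.* After subtracting an element of $\mathcal D$, we are left with a function of compact support in $(0,\infty)$. On functions supported in a fixed compact interval, $\mathcal E^{1/2}$ is equivalent to the $H^\sigma(\mathbb R)$ norm by (3.4). Mollification and linear interpolation finish the proof.

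(3) Use (3.4) and Rellich's theorem on compact intervals. The tails are controlled by (1) and (3.1).

(4) We have $\mathcal E(\phi)=\langle\mathcal Au-\mathcal Av,u-v\rangle<\infty$ and $\int\phi^2d\nu\le\int r^{-sp}\max(u,v)^p\,dm<\infty$. For $\zeta\in\mathcal D$, the identity is the difference of the equations for $u$ and $v$. It extends to $H$ by density. ∎

Let $0<\Lambda_1\le\Lambda_2\le\cdots$ be the eigenvalues of $\mathcal E$ relative to $(\cdot,\cdot)$. For $f,g\in H$ with $fg=0$,
$$\mathcal E(f,g)=-\iint_{(0,\infty)^2}K(r,\rho)f(r)g(\rho)\,dm\,dm. \tag{3.5}$$
So $\mathcal E(|\psi|)<\mathcal E(\psi)$ whenever $\psi$ changes sign. Hence first eigenfunctions have one sign, and $\Lambda_1<\Lambda_2$. Every other eigenfunction changes sign. Otherwise it would be supported disjointly from the first one, and (3.5) would contradict their $\mathcal E$-orthogonality. In particular,
$$\text{if }v=0,\text{ then }\Lambda_1=1\text{ with eigenspace }\mathbb Ru. \tag{3.6}$$

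## 4. An oscillation theorem

Call a vector *good* if it has no four entries, taken in order, with strictly alternating signs. Call a function on $(0,\infty)$ *good* if there are no sets $E_1<E_2<E_3<E_4$ of positive measure on which it has strictly alternating signs. Thus good means at most two sign changes. Limits of good vectors are good, and so are a.e. limits of good functions.

**Lemma 7.** *Let $Q$ be a symmetric bilinear form that is not negative definite on any plane. Suppose $f_1-f_2+f_3\in\ker Q$ and $b_{ij}:=-Q(f_i,f_j)>0$ for $i\neq j$. If $m_1,m_2,m_3>0$ satisfy*
$$b_{13}m_2<\min\{b_{12}m_3,\ b_{23}m_1\},$$
*then $m_1-m_2+m_3>0$.*

*Proof.* The kernel relation gives $Q(f_1,f_1)=b_{13}-b_{12}$ and $Q(f_3,f_3)=b_{13}-b_{23}$. The Gram determinant of $f_1,f_3$ is therefore $b_{12}b_{23}-b_{13}(b_{12}+b_{23})$. If $b_{13}/b_{12}+b_{13}/b_{23}<1$, this Gram matrix would be negative definite. Hence
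$$m_1+m_3>m_2\,(b_{13}/b_{23}+b_{13}/b_{12})\ge m_2.\qquad∎$$

Call a real symmetric $n\times n$ matrix $M$ *admissible* if $a_{ij}:=-M_{ij}>0$ for $i\ne j$ and
$$a_{ik}a_{jl}<\min\{a_{ij}a_{kl},\ a_{il}a_{jk}\}\qquad(i<j<k<l). \tag{4.1}$$
This condition is invariant under cyclic rotation of the indices.

**Lemma 8.** *Every eigenvector for the second smallest eigenvalue of an admissible matrix is good.*

*Proof.* Assume $n\ge4$. By the Perron–Frobenius theorem, the smallest eigenvalue is simple and second eigenvectors take both signs.

*Step 1: all vectors near a good second eigenvector $x$ are good.* Subtract the eigenvalue, so that $Mx=0$ and $M$ has exactly one negative eigenvalue. Place the indices on a circle. The nonzero entries of $x$ form one positive run and one negative run.

No zero lies inside a run. Suppose, say, that $x_o=0$ inside the positive run. Write $x=f_1-f_2+f_3$, where $f_2=x^-$ and $f_1,f_3$ are the parts of $x^+$ on the two sides of $o$. Put $m_i=-(Mf_i)_o>0$. Summing (4.1) against the entries of $f_1,f_2,f_3$ gives the hypothesis of Lemma 7. Thus $(Mx)_o<0$, a contradiction.

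There are no two adjacent zeros between the runs. Otherwise rotate them to positions $n-1$ and $n$. Then $x_1,\dots,x_{n-2}$ changes sign exactly once, and
$$\sum_{i\le n-2}a_{i,n-1}x_i=\sum_{i\le n-2}a_{in}x_i=0 .$$
This is impossible, because $a_{i,n-1}/a_{in}$ is strictly increasing in $i$ by (4.1).

So the only possible zeros are single entries between the runs, and Step 1 follows.

*Step 2: deformation.* For fixed $M$, the good second eigenvectors form an open and closed subset of the projectivized eigenspace. So either all are good or none is. Each alternative defines a relatively closed set of admissible matrices, by compactness of the unit sphere, continuity of eigenvalues and Step 1. The admissible matrices form a convex set in the coordinates $(\log a_{ij},M_{ii})$. It therefore suffices to find one with a good second eigenvector.

Take $M_{ij}=-\cosh(|i-j|-n/2)$ for all $i,j$. This matrix is circulant. Strict log-convexity of $\cosh$ gives $a_{ik}a_{jl}<a_{il}a_{jk}$, and rotation gives the other half of (4.1). If $T$ is the adjacency matrix of the $n$-cycle, then
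$$-(2\cosh(1)I-T)M=2\sinh(1)\sinh(n/2)\,I .$$
Hence $(\cos(2\pi i/n))_i$ is a second eigenvector of $M$, and it is good. ∎

**Proposition 9.** *Every eigenfunction $\psi\in H$ for $\Lambda_2$ is good.*

*Proof.* Normalize $(\psi,\psi)=1$, and let $E$ be the eigenspace.

*Step 1: making the eigenvalue simple.* For $g$ as in Lemma 5, put
$$B_g(f,f')=\iint_{(0,\infty)^2}Kg\,f(r)f'(\rho)\,dm\,dm .$$
This form is bounded on $L^2(W\,dm)$. Every symmetric form on $E$ is the restriction of some $B_g$. Indeed, let $(\psi_i)$ be a basis of $E$. A symmetric matrix $(c_{ij})$ annihilating all such restrictions satisfies $\sum c_{ij}\psi_i(r)\psi_j(\rho)=0$ a.e., so it vanishes.

Choose $g$ with $B_g(f,f)=(f,\psi)^2$ on $E$, and set $\mathcal E_\varepsilon=\mathcal E-\varepsilon B_g$. By first-order perturbation theory [11], $\Lambda_2$ splits into one eigenvalue $\Lambda_2-\varepsilon+o(\varepsilon)$ and possibly others of the form $\Lambda_2+o(\varepsilon)$. So for small $\varepsilon>0$ the second eigenvalue $\Lambda$ of $\mathcal E_\varepsilon$ is simple, with an eigenfunction $\psi_\varepsilon$ that tends to $\psi$ in $L^2(W\,dm)$. In particular $\psi_\varepsilon$ changes sign. It suffices to show that $\psi_\varepsilon$ is good. Note that $\mathcal E_\varepsilon$ is equivalent to $\mathcal E$ and satisfies (3.5) with kernel $K(1+\varepsilon g)$.

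*Step 2: reduction to matrices.* Let $Q=\mathcal E_\varepsilon-\Lambda(\cdot,\cdot)$. Choose $\zeta_n\in\mathcal D$ with $\zeta_n\to\psi_\varepsilon$ in $H$ and a.e. Let $X_n\subset\mathcal D$ be spanned by the restrictions of $|\zeta_n|$ to the finitely many components of $\{\zeta_n\ne0\}$. After normalization these form an orthonormal basis for $(\cdot,\cdot)$. In this basis the matrix of $Q$ is admissible, by (3.5) and Lemma 5.

Let $\mu_1<\mu_2\le\cdots$ be its eigenvalues and $\chi_i\in X_n$ the corresponding orthonormal eigenfunctions. By Lemma 8, $\chi_2$ is good. By min–max and the simplicity of $\Lambda$, we have $\mu_i\ge c>0$ for $i\ge3$, uniformly in $n$. Moreover,
$$Q(\zeta_n^+,\zeta_n^+)=Q(\zeta_n-\psi_\varepsilon,\zeta_n^+)+Q(\zeta_n^-,\zeta_n^+).$$
The first term tends to zero. The second has negative upper limit by (3.5) and Fatou's lemma. So $\mu_1\le-c$ for large $n$.

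Write $\zeta_n=\sum c_i\chi_i$ and put $\eta_n=-c_1\chi_1+\sum_{i\ge3}c_i\chi_i$. Then $\mathcal E_\varepsilon(\eta_n)\le\mathcal E_\varepsilon(\zeta_n)$ is bounded, so
$$c\sum_{i\ne2}c_i^2\le Q(\zeta_n,\eta_n)=Q(\zeta_n-\psi_\varepsilon,\eta_n)\to0 .$$
Thus the good functions $c_2\chi_2$ converge to $\psi_\varepsilon$ in $L^2(W\,dm)$, and $\psi_\varepsilon$ is good. ∎

## 5. Second eigenfunctions have nonzero integral

**Lemma 10.** *Every eigenfunction $\psi$ belongs to $L^1(W\,dm)$.*

*Proof.* Suppose $\int|\psi|^aW\,dm<\infty$ for some $a\in(1,2]$, as is the case for $a=2$. Let
$$g_\varepsilon(t)=t\max(|t|,\varepsilon)^{a-2},\qquad G_\varepsilon(t)=\int_0^t\sqrt{g_\varepsilon'} .$$
Both functions are Lipschitz. By the Cauchy–Schwarz inequality and the eigenvalue equation,
$$\mathcal E(G_\varepsilon(\psi))\le\mathcal E(\psi,g_\varepsilon(\psi))\le C\int|\psi|^aW\,dm .$$
Lemma 6(1) and Fatou's lemma give $\int|\psi|^ad\nu<\infty$.

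The weight $\omega$ grows at most polynomially. So by (3.1) there is $t_0>1$ with $\theta\in L^t(\nu)$ for all $t\ge t_0$. Hölder's inequality gives $\int|\psi|^b\theta\,d\nu<\infty$ for $a(1-1/t_0)\le b\le a$. After finitely many repetitions we reach $b=1$. ∎

**Proposition 11.** *Every eigenfunction $\psi$ for $\Lambda_2$ satisfies $\int\psi W\,dm\ne0$. In particular $\Lambda_2<\Lambda_3$.*

*Proof.* The second claim follows from the first, since a linear functional on a space of dimension at least two has a nontrivial kernel.

Suppose $\int\psi W\,dm=0$. By Proposition 9, after a change of sign, $\psi=f_1-f_2+f_3$. Here the $f_i\ge0$ are supported in $(0,a)$, $(a,b)$ and $(b,\infty)$ respectively, with $0\le a<b<\infty$ and $f_2,f_3\ne0$.

*Step 1: $\int\psi\,\omega\,dm\in(0,\infty]$.* If $f_1=0$, the strict monotonicity of $V$ gives
$$0=\int V\psi\,\omega\,dm<V(b)\int\psi\,\omega\,dm .$$
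If $f_1\ne0$, then all $f_i$ lie in $H$, by Lemma 6(2) applied to $\psi^+$. Let $m_i=\int f_i\,\omega\,dm$. The numbers $m_1,m_2$ are finite, and we may assume that $m_3$ is too. Integrate (3.3) against $f_1\otimes f_2\otimes f_3$ and use (3.5). This gives the hypothesis of Lemma 7 for $Q=\mathcal E-\Lambda_2(\cdot,\cdot)$. So $m_1-m_2+m_3>0$.

*Step 2: a lower barrier.* By Step 1 there is $\eta\in\mathcal D$ with $0\le\eta\le1$, $\eta=1$ on $(0,b)$, and $\int\eta\psi\,\omega\,dm>0$. For large $\rho$ put
$$P(\rho)=\int K(r,\rho)\,\eta(r)\psi(r)\,dm(r).$$
As $\rho\to\infty$, $\rho^{N+sp}K(r,\rho)\to\omega(r)$ uniformly for $r\in\operatorname{supp}\eta$. So there is $R_0$ beyond $\operatorname{supp}\eta$ such that $P>0$ on $(R_0,\infty)$.

Let $H_0=\{\zeta\in H:\zeta=0\text{ on }(0,R_0)\}$, and let $\tilde\psi$ be the $\mathcal E$-orthogonal projection of $\eta\psi$ onto $H_0^\perp$. On $(0,R_0)$ we have $\tilde\psi=\eta\psi\le\psi$. Hence $\zeta=(\tilde\psi-\psi)^+\in H_0$, and
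$$\mathcal E(\zeta)\le\mathcal E(\tilde\psi-\psi,\zeta)=-\Lambda_2(\psi,\zeta)\le0 .$$
Therefore $\tilde\psi\le\psi$.

*Step 3: the flux at infinity.* Let $e_R$ minimize $\mathcal E$ over $\{\zeta\in H:\zeta\ge1\text{ on }(0,R)\}$. By truncation, $0\le e_R\le1$ and $e_R=1$ on $(0,R)$. By minimality, $\mathcal E(e_R,\zeta)\ge0$ whenever $\zeta\ge0$ on $(0,R)$. In particular $e_{R_0}\perp H_0$.

For $R>R_0$, both $e_R-e_{R_0}$ and $\tilde\psi-\eta\psi$ lie in $H_0$. Thus
$$\begin{aligned}\Lambda_2(\psi,e_R)=\mathcal E(\psi,e_R)&\ge\mathcal E(\tilde\psi,e_R)=\mathcal E(\tilde\psi,e_{R_0})\\&=\mathcal E(\eta\psi,e_{R_0})=\int_{R_0}^\infty P\,(1-e_{R_0})\,dm .\end{aligned}$$
The last integral is independent of $R$, and it is positive because $1\notin L^2(\nu)$. Letting $R\to\infty$ and using Lemma 10, we get $\int\psi W\,dm>0$, a contradiction. ∎

## 6. Varying the relative scale

Fix bubbles $u,v$. A subscript $\lambda$ on $\mathcal E,K,W,\theta,H$ refers to the pair $(u,v_\lambda)$, and $\Lambda_i(\lambda)$ denotes the corresponding eigenvalues. By (1.5) and (3.1),
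$$\theta_\lambda(r)\le C\min(r,1/r)^{sp}+C\min(\lambda r,1/(\lambda r))^{sp}, \tag{6.1}$$
with $C$ independent of $\lambda$.

We use the following compactness fact. Suppose a sequence of pairs converges locally uniformly on $(0,\infty)$ to a pair as in Section 3, possibly with its entries interchanged. Let $\psi_n$ have bounded energy for the respective forms. On compact sets the kernels are uniformly bounded below by $c|r-\rho|^{-1-sp}$. By Lemma 6(1) and Rellich's theorem, a subsequence of $\psi_n$ converges in $L^2_{\rm loc}(0,\infty)$ and a.e. By Fatou's lemma, the limit belongs to the space $H$ of the limiting pair.

**Lemma 12.** *Each $\Lambda_i$ is continuous on $(0,\infty)$.*

*Proof.* On $\mathcal D$, both forms depend continuously on $\lambda$. This follows by dominated convergence, since $K_\lambda\le k(\delta u)^{p-2}$. As $\mathcal D$ is dense in every $H_\lambda$, min–max gives upper semicontinuity.

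Now let $\lambda_n\to\lambda$, and apply the compactness fact to the first $i$ orthonormal eigenfunctions. By (6.1) and Lemma 6(1), their weighted $L^2$ tails at $0$ and $\infty$ are uniformly small. So their limits are orthonormal. Fatou's lemma, applied to each linear combination, gives $\Lambda_i(\lambda)\le\liminf\Lambda_i(\lambda_n)$. ∎

**Lemma 13.** *We have $\Lambda_3(\lambda)>1$ for all small $\lambda$.*

*Proof.* Suppose $\lambda_n\to0$ and $\Lambda_3(\lambda_n)\le1$. The rescaling $\hat\psi(r)=\lambda_n^{-N/q}\psi(r/\lambda_n)$ carries both forms of the pair $(u,v_{\lambda_n})$ to those of $(u_{1/\lambda_n},v)$. In the span of the first three eigenfunctions, choose $\psi_n$ with
$$\int\psi_n^2W_{\lambda_n}dm=1,\qquad\mathcal E_{\lambda_n}(\psi_n)\le1,\qquad\int_1^2\psi_n\,dr=\int_1^2\hat\psi_n\,dr=0 .$$
Both $v_{\lambda_n}$ and $u_{1/\lambda_n}$ tend to zero locally uniformly on $(0,\infty)$, the latter because $\gamma>N/q$. So along a subsequence, $\psi_n\to f$ and $\hat\psi_n\to g$ in $L^2_{\rm loc}$ and a.e. The limits lie in the spaces of the pairs $(u,0)$ and $(v,0)$.

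For fixed $T>1$ and large $n$, the intervals $[1/T,T]$ and $\lambda_n^{-1}[1/T,T]$ are disjoint. By (6.1) and Lemma 6(1), the integral of $\psi_n^2W_{\lambda_n}$ outside them is at most $CT^{-sp}$. Apply Fatou's lemma to the energy within each interval, and then let $T\to\infty$. We obtain
$$\mathcal E_{(u,0)}(f)+\mathcal E_{(v,0)}(g)\le1=\int u^{q-2}f^2dm+\int v^{q-2}g^2dm .$$
By (3.6), $f\in\mathbb Ru$ and $g\in\mathbb Rv$. Both have zero integral over $(1,2)$, so $f=g=0$. This contradicts the last equality. ∎

**Lemma 14.** *Let $\lambda_*\in(0,\infty]$, and suppose $u\ne v_\lambda$ for all $\lambda<\lambda_*$. Then $u-v_\lambda$ is a first or second eigenfunction for every $\lambda<\lambda_*$.*

*Proof.* For these $\lambda$, Lemma 6(4) shows that $1$ is an eigenvalue. Together with $\Lambda_2<\Lambda_3$, this gives
$$\{\lambda<\lambda_*:\Lambda_3(\lambda)>1\}=\{\lambda<\lambda_*:\Lambda_2(\lambda)\ge1\}.$$
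By Lemma 12 this set is open and closed in $(0,\lambda_*)$. By Lemma 13 it is nonempty. So it is the whole interval, and $1\in\{\Lambda_1(\lambda),\Lambda_2(\lambda)\}$. ∎

**Proof of Theorem 1.** Suppose $u\ne v_\lambda$ for all $\lambda>0$. First eigenfunctions have one sign, so Lemma 14 and Proposition 11 give, for every $\lambda>0$,
$$0\ne\int(u-v_\lambda)W_\lambda\,dm=\int u^{q-1}dm-\lambda^{-N/q}\int v^{q-1}dm .$$
Both integrals on the right are finite and positive, so the right side vanishes for some $\lambda$. This contradiction proves that $u=v_\lambda$ for some $\lambda$. Statements 1 and 2 follow from (A) and (B). ∎

**Proof of Theorem 2.** Take $v=u$ and $\lambda_*=1$. For $\lambda<1$, the function $u-u_\lambda$ is nonzero, and it changes sign because $\|u\|_q=\|u_\lambda\|_q$. By Lemma 14, $\Lambda_2(\lambda)=1$. Lemma 12 and Proposition 11 then give
$$\Lambda_1(1)<\Lambda_2(1)=1<\Lambda_3(1).$$
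The second variation is exactly $\mathcal E-(\cdot,\cdot)$ for the pair $(u,u)$. So it has Morse index one and a one-dimensional kernel.

By the proof of Lemma 12, along a sequence $\lambda\uparrow1$ the normalized first and second eigenfunctions converge a.e. to orthonormal functions with energies at most $\Lambda_1(1)$ and $1$. These limits are therefore first and second eigenfunctions. On the other hand,
$$\frac{u-u_\lambda}{1-\lambda}\to\frac Nqu+ru'\quad\text{a.e.},$$
and this limit is not identically zero because $u$ is bounded and positive. Hence it spans the kernel. ∎
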